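\documentclass[12pt,reqno]{amsart}

\usepackage[textheight=21.8cm,textwidth=15.2cm,headsep=1cm,centering]{geometry}
\usepackage{amssymb}
\usepackage{dsfont}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cara}{\mathds{1}}
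\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Calibrations and partial regularity for level set flows]
{Calibrations for level set flows and \\ generic partial regularity for nonlocal \\ and classical mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We let the leaves of a foliation by closed hypersurfaces of $\R^n$ move by their fractional mean curvature of order $s\in(0,1)$,
and we show that at every later time they admit a calibration whose divergence is a measure of bounded mass.
From this and from an improvement of flatness for viscosity solutions we obtain a partial regularity theorem,
valid past singularities, for all $n$ and $s$. For almost every leaf, and for every smooth strictly mean convex initial set,
the flow is $C^{1,\gamma}$ outside a closed set of parabolic codimension at least $s$ in its space-time track.

We also treat the classical mean curvature flow. In every dimension, and with no convexity, entropy, or multiplicity assumption,
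the flow of almost every leaf is smooth outside a closed set of parabolic codimension at least two in its track.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$, $s\in(0,1)$, and $K(z):=|z|^{-n-s}$. The interaction of two disjoint measurable subsets of $\R^n$
and the \emph{fractional perimeter} of Caffarelli, Roquejoffre, and Savin~\cite{CRS} are
$$
\Lc(A,B):=\int_A\int_B K(x-y)\,dy\,dx \qquad\text{and}\qquad \Pc(E):=\Lc(E,E^c).
$$
The first variation of $\Pc$ is the \emph{nonlocal mean curvature}, given at $x\in\partial E$ by the principal value
$$
H[E](x):=\int_{\R^n}\left(\cara_{E^c}(y)-\cara_E(y)\right)K(x-y)\,dy.
$$
Sets $E_t$ move by \emph{fractional mean curvature flow} when their outer normal velocity is $-H[E_t]$.
Asking this of all the superlevel sets of a function $u$ leads to the level set equation
\begin{equation}\label{lsf}
\partial_t u(x,t)+|\nabla u(x,t)|\,H\big[\{u(\cdot,t)\geq u(x,t)\}\big](x)=0 .
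\end{equation}
Imbert~\cite{I} proved that \eqref{lsf} has a unique global viscosity solution for each bounded Lipschitz initial datum;
see also Caffarelli and Souganidis~\cite{CS} and Chambolle, Morini, and Ponsiglione~\cite{CMP}.

We are interested in the regularity of the level sets $\Gamma^\lambda:=\{u=\lambda\}\subset\R^n\times(0,\infty)$.
A smooth closed hypersurface stays smooth for a short time~\cite{JL}, and there are regularity results for entire graphs and for sets
close to them~\cite{Ca,CN}. On the other hand, necks may pinch even in the plane~\cite{CSiV}, and level sets may develop an
interior~\cite{CDNV}. We know of no result on the size of the singular set of a general flow.

For the classical mean curvature flow the basic result is Brakke's theorem~\cite{B}. Evans and Spruck~\cite{ES4} showed that it
applies to almost every level set, whose singular set has therefore zero area at almost every time.
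The expected bound is much stronger, namely parabolic dimension at most $n-2$, while the track of the flow has parabolic dimension $n+1$.
White~\cite{W00} proved it for mean convex flows. In general the obstacle is that several sheets may come together with higher multiplicity.
Bamler and Kleiner~\cite{BK} excluded this for surfaces in~$\R^3$. In higher dimensions the theory of generic flows
relies on assumptions, such as low entropy, which rule it out; see~\cite{CCMS1,CCMS2}.
The nonlocal flow presents a further difficulty, since no analogue of Huisken's monotonicity formula is available for it.

Our substitute comes from the theory of calibrations. Cabr\'e~\cite{C} showed that, if the level sets of a function $u$ have zero nonlocal
mean curvature, then the field $\sign(u(x)-u(y))$ produces a null-Lagrangian, and hence all of them are minimizers;
see also Pagliari~\cite{P}. Nonlocal calibrations have recently been used to find singular minimizing cones~\cite{dPW,NP,Pa}.

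In this article we show that a form of this structure survives when the foliation moves and becomes singular.
At each time $t$ there exist a field $\zeta_t$, with $|\zeta_t|\leq 1$ and equal to $\sign(u(x,t)-u(y,t))$ wherever this sign is not zero,
and a measure $m_t$, such that
\begin{equation}\label{cal}
\Cc_t(v):=\frac12\int_{\R^n}\int_{\R^n}\zeta_t(x,y)\left(v(x)-v(y)\right)K(x-y)\,dx\,dy=\int_{\R^n}v\,dm_t
\end{equation}
for all Lipschitz functions $v$ with compact support. The null-Lagrangian of~\cite{C} corresponds to $m_t=0$.
What we prove is that the mass of $m_t$ is bounded in terms of the initial foliation only.
This is a nonlocal counterpart of the $L^1$ curvature estimate of Evans and Spruck~\cite{ES3}.

Section~2 uses the calibration to prove our first main result. Let $\Hc^d_{1+s}$ be the Hausdorff measure for the scaling
$(x,t)\mapsto(rx,r^{1+s}t)$ of the equation, in which the track of a smooth flow has dimension $n+s$.
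Then, for almost every $\lambda$, the level set $\Gamma^\lambda$ is of class $C^{1,\gamma}$ outside a closed set $\Sing\Gamma^\lambda$, and
\begin{equation}\label{main1}
\Hc^{n}_{1+s}\big(\Sing\Gamma^\lambda\big)<\infty .
\end{equation}
In particular, at almost every time the singular set has dimension at most $n-1-s$.
The same holds, with no genericity, for the flow of every smooth bounded set with positive nonlocal mean curvature.
To prove it we compare each level set with its translates, an idea introduced for minimizers by Savin and Valdinoci~\cite{SV}
and made quantitative by Cinti, Serra, and Valdinoci~\cite{CSV}. Our level sets minimize nothing,
but the calibration bounds their failure to do so on average in $\lambda$.

Section~3 constructs the calibration, by means of a monotone approximation of~\eqref{lsf}.

In Section~4 we prove that flat viscosity solutions are $C^{1,\gamma}$ for all $\gamma<s$. This is the parabolic version of the
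improvement of flatness of~\cite{CRS}. We follow the scheme of that paper and of Savin~\cite{S}, with barriers driven by an ordinary
differential equation as in Silvestre~\cite{Si}. For recent progress on the elliptic problem without minimality,
see~\cite{KT,WW}, and for generic regularity of minimizers, see~\cite{DFV}.

Section~5, which is independent of the others, contains our second main result. For the classical flow in any dimension
and almost every $\lambda$, the level set $\Gamma^\lambda$ is smooth outside a closed set with
\begin{equation}\label{main2}
\dim_{\rm par}\Sing\Gamma^\lambda\leq n-1 .
\end{equation}
Thus, at almost every time the singular set has dimension at most $n-3$.
As far as we know, for $n\geq 4$ no bound below the dimension of the flow itself was available without
additional assumptions. Here the foliation enters through its positive Jacobi field. By the noncollapsing argument of
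Andrews~\cite{A}, sheets can only come together where this field blows up, and we show that it cannot blow up on a set of
codimension smaller than two.

We do not claim that these bounds are optimal. Estimate \eqref{main2} is one dimension short of the expected one, and we expect
that the dimension in \eqref{main1} can be lowered to $n-1$. Our method gives no information on the exceptional null set of leaves.

\section{The calibration. Partial regularity}

In Sections 2 to 4 we set $\sigma:=1+s$ and use the distance
$$
d\big((x,t),(y,\tau)\big):=\max\big(|x-y|,|t-\tau|^{1/\sigma}\big).
$$
Its balls are the cylinders $C_r(x,t)=B_r(x)\times(t-r^\sigma,t+r^\sigma)$, and its Hausdorff measures are $\Hc^d_\sigma$.
We also write $Q_r(x,t):=B_r(x)\times(t-r^\sigma,t]$ and $x=(x',x_n)$. Centers are omitted when they are the origin.

Recall that a bounded continuous function $u$ is a viscosity subsolution of \eqref{lsf} if
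\begin{equation}\label{visc}
\partial_t\varphi+|\nabla\varphi|\,H\big[\{\varphi(\cdot,t)\geq\varphi(x,t)\}\big](x)\leq 0
\end{equation}
at every global maximum $(x,t)$ of $u-\varphi$, for each smooth $\varphi$ with bounded derivatives.
The second term is understood to be zero when $\nabla\varphi(x,t)=0$. It is a solution if $u$ and $-u$ are subsolutions.
We refer to \cite{I,CMP} for the comparison principle and for its consequence that the motion of a level set
does not depend on the function used to describe it.

\begin{definition}\label{def:datum}
A function $g$ is a \emph{foliated initial datum} if $g=\psi\circ h$, where:
\begin{itemize}
\item[(i)] $h\in C^2(\R^n)$, the set $\{h\geq 0\}$ is compact, and $\nabla h\neq 0$ in $\{0\leq h\leq 1\}$;
\item[(ii)] $\psi$ is smooth, $\psi=0$ in $(-\infty,0]$, $\psi=1$ in $[1,\infty)$, and $\psi'>0$ in $(0,1)$.
\end{itemize}
\end{definition}

For instance, the boundary of any bounded $C^2$ open set and its nearby parallel hypersurfaces are the level sets of such a function.
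Let $u$ be the solution with $u(\cdot,0)=g$. We have $0\leq u\leq 1$ and, by comparison with shrinking balls,
$u$ has compact support in $\R^n\times[0,\infty)$. We write $E^\lambda_t:=\{u(\cdot,t)>\lambda\}$.

\begin{definition}\label{def:reg}
A point of $\Gamma^\lambda$ is \emph{regular} if, after a rotation and in a neighborhood of the point in space-time,
$\{u>\lambda\}=\{x_n<v(x',t)\}$ and $\{u<\lambda\}=\{x_n>v(x',t)\}$, where
\begin{equation}\label{c1g}
\big|v(y',\tau)-v(x',t)-\nabla v(x',t)\cdot(y'-x')\big|\leq C\big(|y'-x'|+|t-\tau|^{1/\sigma}\big)^{1+\gamma}
\end{equation}
for some $\gamma\in(0,s)$. The remaining points form the set $\Sing\Gamma^\lambda$, which is closed in $\R^n\times(0,\infty)$.
Its slice at time $t$ is denoted by $\Sing_t\Gamma^\lambda$.
\end{definition}

The following is our main result on the nonlocal flow.

\begin{theorem}\label{thm:main}
Let $n\geq 2$ and $s\in(0,1)$, and let $u$ be the solution of \eqref{lsf} with a foliated initial datum. Then, for almost every $\lambda\in(0,1)$,
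we have:

{\rm (a)} $\Hc^n_\sigma(\Sing\Gamma^\lambda)<\infty$.

{\rm (b)} $\Hc^{n-1-s}(\Sing_t\Gamma^\lambda)<\infty$ for almost every $t>0$.

{\rm (c)} Near each regular point, \eqref{c1g} holds for every $\gamma\in(0,s)$.
\end{theorem}

The proof rests on two propositions. The first one provides the calibration and is proved in Section~3.

\begin{proposition}\label{prop:cal}
Let $u$ be as in Theorem~\ref{thm:main}. Then $u$ is Lipschitz in $\R^n\times[0,\infty)$, and there is a constant $\Lambda$
with the following property. For every $t\geq 0$ there exist a measurable function $\zeta_t:\R^n\times\R^n\to[-1,1]$
and a signed measure $m_t$, with $|m_t|(\R^n)\leq\Lambda$, such that \eqref{cal} holds and
\begin{equation}\label{zeta}
\zeta_t(x,y)\left(u(x,t)-u(y,t)\right)=|u(x,t)-u(y,t)|\quad\text{for a.e.\ }(x,y).
\end{equation}
\end{proposition}

The second one is a regularity criterion, proved in Section~4. It involves the quantity
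$$
D(E):=\int_{B_1}\big|B_1\cap (E\setminus(E+z))\big|\;\big|B_1\cap((E+z)\setminus E)\big|\,dz,
$$
which vanishes for halfspaces.

\begin{proposition}\label{prop:crit}
There exists $\eps_*>0$, depending only on $n$ and $s$, such that the following holds. Let $u$ be a bounded Lipschitz solution of \eqref{lsf}
in $\R^n\times(-1,1)$, with $u(0,0)=\lambda$ and $|\{u=\lambda\}|=0$. If
\begin{equation}\label{small}
\big|\partial_t\cara_{\{u>\lambda\}}\big|(C_1)+\int_{-1}^1D(E_t^\lambda)\,dt\leq\eps_*,
\end{equation}
then the origin is a regular point of $\{u=\lambda\}$.
\end{proposition}

The first term in \eqref{small} is the total variation of the distributional derivative.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a nonnegative Lipschitz function $v$ with compact support, let
$$
\Jc(v):=\frac12\int_{\R^n}\int_{\R^n}|v(x)-v(y)|\,K(x-y)\,dx\,dy=\int_0^\infty\Pc(\{v>\lambda\})\,d\lambda<\infty .
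$$
Fix $t$ and $z$, and write $w=u(\cdot,t)$ and $w_z=w(\cdot-z)$. Proposition~\ref{prop:cal} gives $\Jc(v)\geq\Cc_t(v)$ for all $v$,
with equality for $v=w$. We apply the identity
$$
\Pc(E)+\Pc(F)-\Pc(E\cup F)-\Pc(E\cap F)=2\Lc(E\setminus F,F\setminus E)
$$
to $E=E_t^\lambda$ and $F=E_t^\lambda+z$, and we call $I_\lambda(t,z)$ the interaction on its right-hand side.
Integrating in $\lambda$ and using that $\Jc(w_z)=\Jc(w)$ and that $\Cc_t$ is linear, we get
\begin{equation}\label{overlap}
\begin{split}
2\int_0^1I_\lambda(t,z)\,d\lambda&=2\Jc(w)-\Jc(\max(w,w_z))-\Jc(\min(w,w_z))\\
&\leq\Cc_t(w-w_z)=\int_{\R^n}(w-w_z)\,dm_t\leq\Lambda\|\nabla u\|_{L^\infty}|z| .
\end{split}
\end{equation}
Define
$$
M_\lambda(r):=\big|\partial_t\cara_{\{u>\lambda\}}\big|\big(\R^n\times(0,\infty)\big)+r^{-n-1}\int_0^\infty\int_{B_r}I_\lambda(t,z)\,dz\,dt .
$$
Since $u$ is Lipschitz and has compact support, the coarea formula and \eqref{overlap} bound $\int_0^1M_\lambda(r)\,d\lambda$
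independently of $r$. By Fatou's lemma, for almost every $\lambda$ there exist a constant $M$ and radii $r_j\downarrow0$
with $M_\lambda(r_j)\leq M$. We fix such a $\lambda$. We may assume that $|\Gamma^\lambda|=0$, since this fails for at most countably many values.

Let $r=r_j$, and let $X_1,\dots,X_N$ be a maximal $r$-separated subset of $\Sing\Gamma^\lambda\cap\{t>r^\sigma\}$.
The cylinders $C_r(X_i)$ cover this set and have bounded overlap. By Proposition~\ref{prop:crit},
condition \eqref{small} fails after rescaling $C_r(X_i)$ to $C_1$. Note also that $|A|\,|B|\leq(2r)^{n+s}\Lc(A,B)$ for disjoint subsets of
a ball of radius $r$. Hence, with $X_i=(x_i,t_i)$ and $E=E_t^\lambda$,
\begin{align*}
\eps_*\leq{}& r^{-n}\big|\partial_t\cara_{\{u>\lambda\}}\big|(C_r(X_i))\\
&+Cr^{-2n-1}\int_{t_i-r^\sigma}^{t_i+r^\sigma}\!\int_{B_r}
\Lc\big(B_r(x_i)\cap (E\setminus(E+z)),(E+z)\setminus E\big)\,dz\,dt .
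\end{align*}
Adding these inequalities, we obtain
\begin{equation}\label{count}
Nr^n\leq CM_\lambda(r)\leq CM .
\end{equation}
Letting $j\to\infty$ gives $\Hc^n_\sigma(\Sing\Gamma^\lambda\cap\{t>\tau\})\leq CM$ for all $\tau>0$, and (a) follows.

Next, let $N_j(t)$ be the number of our cylinders which meet $\R^n\times\{t\}$. By \eqref{count},
$\int_0^\infty N_j(t)\,r_j^{n-\sigma}\,dt\leq CM$. Thus $\liminf_jN_j(t)\,r_j^{n-\sigma}$ is finite for almost every $t$, which gives (b).

Finally, at small scales around a regular point the flow is as flat as we wish. Hence (c) follows from Theorem~\ref{thm:flat} below.
\end{proof}

A mean convex flow is a foliation by itself, and this removes the genericity.

\begin{corollary}\label{cor:mc}
Let $E_0\subset\R^n$ be a smooth bounded open set with $H[E_0]>0$ on $\partial E_0$. Then the level set flow of $\partial E_0$
satisfies {\rm (a)}, {\rm (b)}, and {\rm (c)} of Theorem~\ref{thm:main}.
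\end{corollary}

\begin{proof}
By \cite{JL} there is a classical solution $E_t$ for a short time, smooth for $t>0$. By comparison it agrees with the level set flow.
Its curvature is positive for small $t$, and hence for small $0<t_1<t_2$ the arrival time $T$, defined by $x\in\partial E_{T(x)}$,
is smooth and has no critical points in a neighborhood of $\{t_1\leq T\leq t_2\}$. Extend $h=(T-t_1)/(t_2-t_1)$ to a function
as in Definition~\ref{def:datum}, with $h>1$ in $E_{t_2}$ and $h<0$ outside $\overline{E_{t_1}}$.
For the corresponding solution, each $\Gamma^\lambda$ with $0<\lambda<1$ is a time translate of the part of the flow of $\partial E_0$ which follows
some time in $(t_1,t_2)$. It suffices to take one $\lambda$ for which Theorem~\ref{thm:main} holds.
\end{proof}

\section{A monotone approximation and the construction of the calibration}

Let $K_\eps:=K\cara_{\R^n\setminus B_\eps}$. We first record a cancellation property. Assume that $\varphi$ is a function with
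$\nabla\varphi(x)=p$ and $|D^2\varphi|\leq 2M$ in $B_1(x)$. If $|z|<1$ and $|p\cdot z|>(M+1)|z|^2$, then the two numbers $\varphi(x)-\varphi(x\pm z)$
have opposite signs, and their absolute values exceed $|z|^2$. The set $Z$ of the remaining $z$ satisfies, for $\rho\leq1$ and bounded $p$,
\begin{equation}\label{cancel}
\int_{Z\cap B_\rho}K\,dz\leq C\frac{\rho^{1-s}}{|p|}\qquad\text{and}\qquad\int_ZK_\eps\,dz\leq C(|p|+\eps)^{-s}.
\end{equation}
Indeed, for $r<1$ the set $Z$ occupies at most a fraction $Cr/|p|$ of the sphere $\partial B_r$.

Following \cite{C}, consider the truncated curvature of the level sets of $g=\psi\circ h$,
$$
H_{K_\eps}[g](x):=\int_{\R^n}\sign(g(x)-g(y))\,K_\eps(x-y)\,dy,\qquad\text{where }\sign(0)=0 .
$$
If $0<h(x)<1$ we may replace $g$ by $h$ in this integral, which is therefore bounded independently of $\eps$ by \eqref{cancel}.
On the sets $\{h\geq1\}$ and $\{h\leq0\}$, the integral of $|H_{K_\eps}[g]|$ is at most their fractional perimeter. Hence
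$$
\Lambda:=1+\sup_{0<\eps<1}\|H_{K_\eps}[g]\|_{L^1(\R^n)}<\infty .
$$

For each $\eps\in(0,1)$ we take a smooth, odd, nondecreasing function $\vartheta_\eps$ which agrees with the sign outside an interval
$(-\delta,\delta)$, and we let
$$
\Ac_\eps v(x):=\int_{\R^n}\vartheta_\eps(v(x)-v(y))\,K_\eps(x-y)\,dy .
$$
As $\delta\downarrow0$ we have $\Ac_\eps g\to H_{K_\eps}[g]$ in $L^1(\R^n)$, by dominated convergence. We fix $\delta\leq\eps^2$ such that
$\|\Ac_\eps g\|_{L^1}\leq\Lambda$. Our approximation of \eqref{lsf} is
\begin{equation}\label{ode}
\partial_tv=F_\eps[v]:=-W^-_\eps[v]\,(\Ac_\eps v)_++W^+_\eps[v]\,(\Ac_\eps v)_-,
\end{equation}
where $a_\pm=\max(\pm a,0)$ and
$$
W_\eps^-[v](x):=\frac1\eps\Big(v(x)-\min_{\overline B_\eps(x)}v\Big),\qquad
W_\eps^+[v](x):=\frac1\eps\Big(\max_{\overline B_\eps(x)}v-v(x)\Big).
$$
For $\varphi$ as above we have $W^\pm_\eps[\varphi](x)=|p|+O(\eps)$. Since $\delta\leq\eps^2$, the contributions of $z$ and $-z$ to $\Ac_\eps\varphi(x)$
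cancel unless $z\in Z$. Thus
\begin{equation}\label{Fbound}
|\Ac_\eps\varphi(x)|\leq C(|p|+\eps)^{-s}\qquad\text{and}\qquad|F_\eps[\varphi](x)|\leq C(|p|+\eps)^{1-s}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:cal}]
The map $F_\eps$ is locally Lipschitz in the Banach space $C_0(\R^n)\cap L^1(\R^n)$. It satisfies
$\|F_\eps[v]\|_{L^\infty}\leq C_\eps\|v\|_{L^\infty}$ and $\|F_\eps[v]\|_{L^1}\leq C_\eps\|v\|_{L^\infty}\|v\|_{L^1}$.
Therefore \eqref{ode} has a global solution $u^\eps$ in this space, with $u^\eps(\cdot,0)=g$.

We first prove that $u^\eps\to u$. If $v_1-v_2$ has a global maximum at a point, then at that point
\begin{equation}\label{mono}
\Ac_\eps v_1\geq\Ac_\eps v_2,\qquad W^-_\eps[v_1]\geq W^-_\eps[v_2],\qquad W^+_\eps[v_1]\leq W^+_\eps[v_2],
\end{equation}
and hence $F_\eps[v_1]\leq F_\eps[v_2]$. It follows that the supremum of the difference of two solutions of \eqref{ode} is
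nonincreasing in time. Comparing $u^\eps$ with its translates in space and in time, and using \eqref{Fbound} for $g$,
we see that the functions $u^\eps$ are bounded and Lipschitz, uniformly in $\eps$.
A subsequence converges locally uniformly to a bounded Lipschitz function $\bar u$.

Let $\bar u-\varphi$ have a global maximum at $(x,t)$, with $t>0$. As usual we may assume that it is strict. Given $R>2$, the function $u^\eps-\varphi$ attains its maximum over
$\overline B_R(x)\times[t/2,2t]$ at points $(x_\eps,t_\eps)\to(x,t)$. Arguing as in \eqref{mono}, at these points we have
$$
\partial_t\varphi\leq-W^-_\eps[\varphi]\,(a_\eps)_++W^+_\eps[\varphi]\,(a_\eps)_-,\qquad\text{with } a_\eps:=\Ac_\eps\varphi-CR^{-s}.
$$
If $\nabla\varphi(x,t)=0$, the right-hand side tends to zero by \eqref{Fbound}. Otherwise, the first bound in \eqref{cancel}
for $|z|<\rho$, and Fatou's lemma for $|z|\geq\rho$, give
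$$
\liminf_{\eps\downarrow0}\Ac_\eps\varphi(x_\eps,t_\eps)\geq H\big[\{\varphi(\cdot,t)\geq\varphi(x,t)\}\big](x).
$$
Letting $R\to\infty$ we obtain \eqref{visc}. Since $F_\eps[-v]=-F_\eps[v]$, the same applies to $-\bar u$. Hence $\bar u=u$ by uniqueness,
and in particular $u$ is Lipschitz.

We now come to the curvature bound. Write $a=\Ac_\eps u^\eps$, $b=\partial_tu^\eps$, and
$$
k(x,y):=\vartheta_\eps'(u^\eps(x)-u^\eps(y))\,K_\eps(x-y),
$$
omitting the time variable. The kernel $k$ is nonnegative and symmetric, and
$$
\partial_ta(x)=\int_{\R^n}k(x,y)\,(b(x)-b(y))\,dy .
$$
By \eqref{ode} we have $b\,\sign(a)=-|b|$. Therefore, almost everywhere,
$$
\partial_t|a|(x)=\sign(a(x))\,\partial_ta(x)\leq\int_{\R^n}k(x,y)\,(|b(y)|-|b(x)|)\,dy .
$$
Since $b\in L^1(\R^n)$ and $k$ is symmetric, the right-hand side has zero integral in $x$. We conclude that
\begin{equation}\label{L1}
\|\Ac_\eps u^\eps(\cdot,t)\|_{L^1(\R^n)}\leq\Lambda\qquad\text{for all }t\geq0 .
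\end{equation}

Fix $t$. Along a subsequence, the functions $\vartheta_\eps(u^\eps(x)-u^\eps(y))\cara_{\{|x-y|\geq\eps\}}$ converge weakly-$*$ in $L^\infty$
to some $\zeta_t$, and $\Ac_\eps u^\eps\,dx$ converges weakly-$*$ to a measure $m_t$, whose mass is at most $\Lambda$ by \eqref{L1}.
Where $u(x)\neq u(y)$ the former functions converge pointwise to $\sign(u(x)-u(y))$, and this gives \eqref{zeta}. Finally, since $\vartheta_\eps$ is odd,
$$
\frac12\int_{\R^n}\int_{\R^n}\vartheta_\eps(u^\eps(x)-u^\eps(y))\,(v(x)-v(y))\,K_\eps(x-y)\,dx\,dy=\int_{\R^n}v\,\Ac_\eps u^\eps\,dx .
$$
If $v$ is Lipschitz with compact support, then $(v(x)-v(y))K(x-y)$ is integrable, and \eqref{cal} follows in the limit.
\end{proof}

\section{A proof that flat viscosity solutions are regular}

In this section a \emph{flow} is a triple $\Ec^+=\{u>\lambda\}$, $\Ec^-=\{u<\lambda\}$, $\Gamma=\{u=\lambda\}$ with $|\Gamma|=0$,
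where $u$ is a bounded Lipschitz solution of \eqref{lsf} in $\R^n$ times a time interval. Time slices are denoted by $E^\pm_t$.
No constant will depend on $u$. The class of flows is invariant under rigid motions, under the scaling $(x,t)\mapsto(rx,r^\sigma t)$,
and under the exchange of $\Ec^+$ and $\Ec^-$.

A flow is \emph{$b$-trapped} in a set $Q$, in the direction of a unit vector $\nu$, if
$$
Q\cap\{x\cdot\nu<-b\}\subset\Ec^+\qquad\text{and}\qquad Q\cap\{x\cdot\nu>b\}\subset\Ec^- .
$$
When no direction is mentioned, $\nu=e_n$. For $Q=Q_r$ the condition is void if $b\geq r$.
We fix $\gamma\in(0,s)$, and constants may depend on $n$, $s$, and $\gamma$.

\begin{theorem}\label{thm:flat}
There exists $\eps_0>0$ such that, if a flow is $\eps_0$-trapped in $Q_1$, then in $Q_{1/4}$ we have
$\Ec^+=\{x_n<v(x',t)\}$ and $\Ec^-=\{x_n>v(x',t)\}$ for a function $v$ satisfying \eqref{c1g}.
\end{theorem}

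It is obtained by iterating the following statement.

\begin{proposition}\label{prop:improve}
There exists $k_0$ with the following property. Let $k\geq k_0$ and $0\in\Gamma$. If for $j=0,\dots,k$ the flow is
$2^{-j(1+\gamma)}$-trapped in $Q_{2^{-j}}$ in some direction $\nu_j$, then the same holds for $j=k+1$.
\end{proposition}

Since $\Ec^+$ and $\Ec^-$ are disjoint, such directions necessarily satisfy
\begin{equation}\label{normals}
|\nu_{j+1}-\nu_j|\leq C2^{-j\gamma}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Take $k_1\geq k_0$ large and $4\eps_0=2^{-k_1(1+\gamma)}$. Given $X=(x,t)\in\Gamma\cap Q_{1/2}$, we rescale $Q_{1/2}(X)$ to $Q_1$.
The hypothesis of Proposition~\ref{prop:improve} then holds for $j\leq k_1$ with $\nu_j=e_n$, and by induction it holds for all $j$.
By \eqref{normals} the directions converge to some $\nu(X)$, with $|\nu(X)-e_n|\leq C2^{-k_1\gamma}$, and
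\begin{equation}\label{expansion}
|(y-x)\cdot\nu(X)|\leq C\,d(X,Y)^{1+\gamma}\qquad\text{for all }Y=(y,\tau)\in\Gamma\cap Q_{1/2}(X).
\end{equation}
A vertical segment joining $\Ec^+$ to $\Ec^-$ must meet $\Gamma$. If $k_1$ is large, \eqref{expansion} shows that in $Q_{1/2}$
it meets $\Gamma$ only once, since two such points would be at distance at most $2\eps_0$. Thus $\Gamma$ is a graph.
Comparing the trapping at two nearby points gives $|\nu(X)-\nu(Y)|\leq C\,d(X,Y)^\gamma$, and \eqref{c1g} follows from \eqref{expansion}.
\end{proof}

The equation will be used only through two standard properties of the open set $\Uc=\Ec^+$ or $\Uc=\Ec^-$, whose slices we call $U_t$.

\begin{itemize}
\item[(V1)] If $B_r(x)\subset U_t$, then $x\in U_\tau$ for $t\leq\tau\leq t+cr^\sigma$.
\item[(V2)] Let $P_t$ be open sets whose boundaries move smoothly near a point $(x_0,t_0)\notin\Uc$, with $x_0\in\partial P_{t_0}$.
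Assume that $P_t\subset U_t$ near $x_0$ for $t\leq t_0$ close to $t_0$. Then the outer normal velocity $V$ of $P_t$ at $(x_0,t_0)$ satisfies
$$
V\geq-H[A](x_0)
$$
for every measurable set $A\subset U_{t_0}$ which agrees with $P_{t_0}$ near $x_0$.
\end{itemize}

Property (V1) is the comparison with shrinking balls. It ensures that a moving barrier contained in $\Uc$ cannot
meet the complement of $\Uc$ for the first time at one of its interior points. Property (V2) is the localized form of the fact that $\cara_\Uc$,
being an increasing limit of continuous relabelings of $\pm u$, is a viscosity supersolution; see \cite{I,CMP}.

We also recall that the curvature of a subgraph $P=\{x_n<\psi(x')\}$ is
\begin{equation}\label{graph}
H[P]=\int_{\R^{n-1}}\left\{G\Big(\frac{\psi(x')-\psi(x'+z)}{|z|}\Big)+G\Big(\frac{\psi(x')-\psi(x'-z)}{|z|}\Big)\right\}\frac{dz}{|z|^{n-1+s}},
\end{equation}
where $G(\tau)=\int_0^\tau(1+\xi^2)^{-(n+s)/2}d\xi$ is odd and $0<G'\leq G'(0)=1$.

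The proof of Proposition~\ref{prop:improve} needs the following decay of oscillation.

\begin{lemma}\label{lem:osc}
There exist $\theta\in(0,1/3)$, $R\geq4$, and $b_0>0$ such that the following holds for $0<b\leq b_0$. Assume that a flow is
\begin{equation}\label{hyp}
\text{$b$-trapped in $Q_R$, \ and \ $2b(r/R)^{1+\gamma}$-trapped in $Q_r$ for all $r\geq R$.}
\end{equation}
Then, after a vertical translation of length $\theta b$, it is $(1-\theta)b$-trapped in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Let $S:=\{|x'|<1,\ |x_n|<b\}$. Since $|\Gamma|=0$, we may assume by symmetry that $\Ec^+$ fills at least half of $S\times(-1,-1/2)$.
The function $t\mapsto|E_t^+\cap S|/|S|$ is lower semicontinuous. Hence it lies above a smooth function $\mu\geq0$ on $[-1,0]$ with
$\int_{-1}^{-1/2}\mu\,dt\geq1/5$.

For constants $c_1\in(0,1]$ and $C_1$ to be chosen, let $m$ solve
$$
m'=c_1\mu-C_1m,\qquad m(-1)=0 .
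$$
Then $0\leq m\leq1$, and $m\geq c_1e^{-C_1}/5$ in $[-1/2,0]$. Let $\eta(x'):=(1+|x'|^2)^{-(n+s)/2}$, and take $\theta>0$ such that
$m\eta\geq4\theta$ for $|x'|\leq1$ and $t\geq-1/2$. Our barrier is
$$
\psi(x',t):=b\big(-1+m(t)\eta(x')-\theta(t+2)\big),\qquad P_t:=\{x_n<\psi(x',t)\}.
$$
We have $\psi\geq b(-1+2\theta)$ for $|x'|\leq1$ and $t\geq-1/2$. Thus, it suffices to show that
$\overline{P_t}\cap\overline B_{R/2}\subset E_t^+$ for all $t\in[-1,0]$.

This holds for $t=-1$. Suppose that it fails for the first time at a point $(x_0,t_0)$. By \eqref{hyp}, $-b\leq(x_0)_n\leq\psi(x_0',t_0)$.
Hence $\eta(x_0')\geq\theta$, and $|x_0|\leq R/4$ if $R$ is large. By (V1), $x_0\in\partial P$ and $P\cap B_{R/2}\subset E^+$,
where we omit the time $t_0$. We apply (V2) to
$$
A=(P\cap E^+)\cup\big((E^+\cap S)\setminus B_\kappa(x_0)\big)
$$
and let $\kappa\downarrow0$. This gives
\begin{equation}\label{three}
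V\geq-H[P](x_0)+2\int_{(E^+\cap S)\setminus P}K(x_0-y)\,dy-2\int_{P\setminus E^+}K(x_0-y)\,dy .
\end{equation}
We estimate the three terms, with $\eta$ evaluated at $x_0'$. Since
$$
2\eta(x')-\eta(x'+z)-\eta(x'-z)\leq C\eta(x')\min(1,|z|^2),
$$
formula \eqref{graph} gives $H[P](x_0)\leq Cbm\eta$. Next, $K(x_0-y)\geq c\eta$ for $y\in S$, while
$|(E^+\cap S)\setminus P|\geq(\mu-m)_+|S|$. Finally, $P\setminus E^+$ is contained in $\{y_n<0\}\setminus B_{R/2}$.
Summing over dyadic annuli, and using \eqref{hyp} and $\gamma<s$, we bound the last integral by $CbR^{-\sigma}$.
Therefore, for suitable $c_1$ and $C_1$ depending only on $n$ and $s$, which we now fix, \eqref{three} becomes
$$
V\geq b\big(\eta(c_1\mu-C_1m)-CR^{-\sigma}\big)=b\big(\eta m'-CR^{-\sigma}\big).
$$
On the other hand, $V=\partial_t\psi/\sqrt{1+|\nabla\psi|^2}\leq b(\eta m'-\theta+Cb^2)$.
This is a contradiction when $R$ is large and $b_0$ is small.
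\end{proof}

The lemma can be iterated. Indeed, the translated flow is $(1+\theta)b$-trapped in $Q_r$ for $r\leq R/2$, and
$3b(2r/R)^{1+\gamma}$-trapped in $Q_r$ for $r\geq R/2$. Since $\theta<1/3$, both quantities are at most $2(1-\theta)b(2r)^{1+\gamma}$ when $r\geq1/2$.
Thus, after dilating by the factor $2R$, hypothesis \eqref{hyp} holds again, with $2R(1-\theta)b$ in place of $b$.

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Suppose that the statement fails for a sequence of flows with $k\to\infty$. We dilate them by $2^k$ and set $a_k:=2^{-k\gamma}$.
After a rotation, $\nu_k=e_n$. By \eqref{normals}, the new flows $\Ec_k^\pm$ are
\begin{equation}\label{growth}
Ca_kr^{1+\gamma}\text{-trapped in }Q_r\text{ for all }r\geq1 .
\end{equation}
Around each point $(x',0,t)$ of a given compact set, \eqref{hyp} holds with $b=Ca_k$. The number of times that we can iterate Lemma~\ref{lem:osc}
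tends to infinity with $k$. By the Arzel\`a--Ascoli argument, along a subsequence there is a continuous function $v$ in
$\R^{n-1}\times(-\infty,0]$ such that, for all $\rho,\kappa>0$ and for $k$ large,
\begin{equation}\label{conv}
Q_\rho\cap\{x_n<a_k(v-\kappa)\}\subset\Ec_k^+\qquad\text{and}\qquad Q_\rho\cap\{x_n>a_k(v+\kappa)\}\subset\Ec_k^- .
\end{equation}
Moreover, $v(0,0)=0$ and $|v|\leq C(1+|x'|+|t|^{1/\sigma})^{1+\gamma}$.

The linearization of \eqref{graph} is
$$
L\varphi(x'):=\int_{\R^{n-1}}\frac{2\varphi(x')-\varphi(x'+z)-\varphi(x'-z)}{|z|^{n-1+\sigma}}\,dz,
$$
a positive multiple of $(-\Delta)^{\sigma/2}$. Let $p_t(z)=t^{-(n-1)/\sigma}p_1(t^{-1/\sigma}z)$ be its heat kernel. Recall that $p_1$ and its derivatives are
$O(|z|^{-(n-1)-\sigma})$ at infinity. Given $T>0$, we claim that
\begin{equation}\label{repr}
v(\cdot,t)=w(\cdot,t):=p_{t+T}*v(\cdot,-T)\qquad\text{for }-T<t\leq0 .
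\end{equation}

To see this, fix $\beta\in(1+\gamma,\sigma)$. The function $L(1+|x'|^2)^{\beta/2}$ is bounded. Hence, for a suitable $C_2$ and every $\kappa>0$,
$$
\varphi:=w-\kappa\big((1+|x'|^2)^{\beta/2}+C_2(t+T)\big)\qquad\text{satisfies}\qquad\partial_t\varphi+L\varphi\leq-\kappa .
$$
The set $\{\varphi\geq v\}$ is a compact subset of $\R^{n-1}\times(-T,0]$. Suppose that $\max(\varphi-v)>0$. For $\rho$ large, let $c_k$ be the maximum of
$\varphi(x',t)-x_n/a_k$ over the compact set $(\overline B_\rho\times[-T,0])\setminus\Ec_k^+$, and let $X_k$ be a point where it is attained.
By \eqref{conv}, $c_k\to\max(\varphi-v)$, and the points $X_k$ accumulate on $\{\varphi\geq v\}\cap\{x_n=0\}$.
We may thus apply (V2) at $X_k$ to $P_t=\{x_n<a_k(\varphi-c_k)\}$, taking for $A$ the intersection of $P_t$ with the slice of $\Ec_k^+$.
By \eqref{growth}, $P_t\setminus A\subset\{|y|\geq\rho,\ |y_n|\leq Ca_k|y|^\beta\}$. Consequently, at $X_k$,
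$$
\frac{a_k\,\partial_t\varphi}{\sqrt{1+a_k^2|\nabla\varphi|^2}}\geq-H[P_t]-Ca_k\rho^{\beta-\sigma}.
$$
We divide by $a_k$ and let $k\to\infty$, using \eqref{graph} and dominated convergence. This gives $-\kappa\geq-C\rho^{\beta-\sigma}$,
with $C$ independent of $\rho$, which is false for $\rho$ large. Thus $\varphi\leq v$, and $w\leq v$ since $\kappa$ is arbitrary.
The opposite inequality follows by exchanging $\Ec^+$ and $\Ec^-$, and \eqref{repr} is proved.

At any fixed point, \eqref{repr} and the growth of $v$ give $|D^2v|\leq CT^{(\gamma-1)/\sigma}$ for all large $T$. Hence each $v(\cdot,t)$ is affine and then,
by \eqref{repr} again, it does not depend on $t$. That is, $v=\xi\cdot x'$. By \eqref{conv}, for $k$ large the flow is
$2^{-1-\gamma}a_k$-trapped in $Q_{1/2}$ in the direction of $(-a_k\xi,1)$. This contradicts the choice of the sequence.
\end{proof}

Condition \eqref{small} only gives flatness in measure. The next lemma turns it into uniform flatness.

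\begin{lemma}\label{lem:clear}
There exists $\eps_1>0$ such that, if $\Uc=\Ec^\pm$ and the set $Z:=(B_3\times(-1,0))\setminus\Uc$ has measure at most $\eps_1$, then $(0,0)\in\Uc$.
\end{lemma}

\begin{proof}
By the Hardy--Littlewood inequality for the distance $d$, there is a point $(x_0,t_0)\in\Uc\cap(B_{1/4}\times(-1,-1/2))$ such that
$|Z\cap C_r(x_0,t_0)|\leq C\eps_1r^{n+\sigma}$ for all $r>0$. For $t_0<t\leq0$, set $\rho(t):=(t-t_0)^{1/\sigma}$. The function
$$
t\mapsto\rho^{-n}\,|B_{2\rho}(x_0)\setminus U_t|
$$
is bounded, upper semicontinuous, and zero near $t_0$. Summing over dyadic values of $\rho$, we see that it has a smooth majorant $\omega$,
also zero near $t_0$, with
$$
\int_{t_0}^t\omega\rho^{-s}\,d\tau\leq C\eps_1\rho(t)\qquad\text{for all }t\in(t_0,0].
$$
Given $\kappa\in(0,1/4)$, let
$$
r(t):=\rho(t)-2\kappa^{-n-s}\int_{t_0}^t\omega\rho^{-s}\,d\tau .
$$
If $\eps_1$ is small in terms of $\kappa$, then $\rho/2\leq r\leq\rho$. In particular $r(0)\geq1/4$, and it suffices to show that
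$\overline B_{r(t)}(x_0)\subset U_t$ for all $t\in(t_0,0]$.

This is true near $t_0$, since $\Uc$ is open. If it fails for the first time at $(x,t)$, then $x\in\partial B_r(x_0)$ by (V1).
Let $A$ agree with $B_r(x_0)$ in $B_{\kappa\rho}(x)$ and with $U_t$ elsewhere. The ball $B_{\kappa\rho}(x)$ contributes at most
$C(\kappa\rho)^{1-s}/r$ to $H[A](x)$. Outside of it we write $\cara_{A^c}-\cara_A=2\cara_{A^c}-1$, and we split the complement of $U_t$
into its parts inside and outside $B_{2\rho}(x_0)$. This gives
$$
H[A](x)\leq\rho^{-s}\big(C-c\kappa^{-s}+2\kappa^{-n-s}\omega\big).
$$
We fix $\kappa$ so that $C-c\kappa^{-s}\leq-1$. Then (V2) yields $r'\geq\rho^{-s}(1-2\kappa^{-n-s}\omega)$.
This is impossible, since $r'=\rho^{-s}(1/\sigma-2\kappa^{-n-s}\omega)$ and $\sigma>1$.
\end{proof}

We can now establish the criterion used in Section~2. The first part of the argument follows \cite{CSV}.

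\begin{proof}[Proof of Proposition~\ref{prop:crit}]
We first show that, if $D(E_k)\to0$, then a subsequence of $E_k$ converges in $L^1(B_{1/2})$ to a halfspace, which may contain the ball or miss it.

The two factors in the definition of $D(E)$ differ by at most $C|z|$, since their difference is $|B_1\cap E|-|B_1\cap(E+z)|$.
Their sum is $\|\cara_E-\cara_{E+z}\|_{L^1(B_1)}$. Using $a+b\leq|a-b|+2\sqrt{ab}$ and averaging over $z\in B_\rho$, we get
$$
\Big\|\cara_E-\cara_E*\frac{\cara_{B_\rho}}{|B_\rho|}\Big\|_{L^1(B_1)}\leq C\rho+C\rho^{-n/2}D(E)^{1/2}\qquad\text{for }0<\rho<1 .
$$
Hence a subsequence of $E_k$ converges in $L^1(B_1)$ to some set $E$. For almost every $z\in B_{1/2}$, and then for all of them by continuity,
$\cara_E-\cara_{E+z}$ does not change sign in $B_{1/2}$. Thus each directional derivative of $\cara_E$ is a measure of constant sign in $B_{1/2}$.
Let $\chi\geq0$ be a test function in this ball. If $e$ is orthogonal to the vector $\int_E\nabla\chi\,dx$, then $\partial_e\cara_E$ vanishes in $\{\chi>0\}$.
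It follows that in $B_{1/2}$ the function $\cara_E$ is a monotone function of one variable, as claimed.

Now assume \eqref{small}. For almost all times $t$ and $\tau$ we have $|(E_t^+\triangle E_\tau^+)\cap B_1|\leq\eps_*$,
and $D(E^+_\tau)\leq\eps_*$ for a set of times of positive measure. Hence there is a halfspace $\Pi$ such that
the measure of $\Ec^+\triangle(\Pi\times\R)$ in $B_{1/2}\times(-1,1)$ is as small as we wish, provided that $\eps_*$ is small.
Since $|\Gamma|=0$, the same holds for $\Ec^-$ and $\Pi^c$.

Fix a small $\rho>0$. If $\eps_*$ is small in terms of $\rho$, we can use Lemma~\ref{lem:clear} at scale $\rho$. It shows that a point
$(x,t)\in C_{1/4}$ belongs to $\Ec^+$ if $B_{3\rho}(x)\subset\Pi$, and to $\Ec^-$ if $B_{3\rho}(x)\subset\Pi^c$.
Since $0\in\Gamma$, the origin is within distance $3\rho$ of $\partial\Pi$. Therefore, after a rotation, the flow is $6\rho$-trapped in $C_{1/4}$.
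We take $\gamma=s/2$ and $24\rho\leq\eps_0$, and we apply Theorem~\ref{thm:flat} in $Q_{1/4}(0,\tau)$ with $\tau=16^{-\sigma}/2$.
Its conclusion holds in $Q_{1/16}(0,\tau)$, which is a neighborhood of the origin.
\end{proof}

\section{The singular set of a generic classical flow}

From now on $\sigma=2$, and $C_r$ denotes parabolic cylinders in $\R^n\times\R$ or in $\R^{n+1}\times\R$.
Given $g\in C_c^\infty(\R^n)$, let $u$ be the viscosity solution \cite{CGG,ES1} of
\begin{equation}\label{mcf}
\partial_tu=|\nabla u|\operatorname{div}\Big(\frac{\nabla u}{|\nabla u|}\Big),\qquad u(\cdot,0)=g .
\end{equation}
A point of $\Gamma^\lambda=\{u=\lambda\}\cap\{t>0\}$ is now called regular if, in a neighborhood of it, $\Gamma^\lambda$ is the track of a smooth
embedded mean curvature flow of hypersurfaces. The other points form $\Sing\Gamma^\lambda$.

\begin{theorem}\label{thm:classical}
Let $n\geq3$ and $g\in C_c^\infty(\R^n)$. Then, for almost every $\lambda\in\R$, the set $\Sing\Gamma^\lambda$ has parabolic Hausdorff dimension at most $n-1$.
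Moreover, for almost every $t$, the set $\Sing_t\Gamma^\lambda$ has Hausdorff dimension at most $n-3$.
\end{theorem}

We first recall the tools that we need. Let $N_t\subset\R^{n+1}$ be a smooth mean curvature flow of periodic graphs, with area measure $\mu$ and
second fundamental form~$A$. We write $\Box:=\partial_t-\Delta$ for the heat operator along the normal motion, and
$$
\rho_{X',t'}(X,t):=(4\pi(t'-t))^{-n/2}\exp\Big(-\frac{|X-X'|^2}{4(t'-t)}\Big).
$$
The monotonicity formula \cite{H,EH} states that, for smooth periodic functions $G\geq0$,
\begin{equation}\label{huisken}
\frac{d}{dt}\int_{N_t}G\,\rho_{X',t'}\,d\mu\leq\int_{N_t}(\Box G)\,\rho_{X',t'}\,d\mu .
\end{equation}
In particular $\Theta(X',t',r):=\int_{N_{t'-r^2}}\rho_{X',t'}\,d\mu$ is nondecreasing in $r$. White's local regularity theorem~\cite{W05}
provides constants $\eta_0\in(0,1)$ and $C$, depending only on $n$, such that
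\begin{equation}\label{white}
\Theta(\cdot,\cdot,r)\leq1+\eta_0\ \text{ in }C_r(X_0,t_0)\quad\Longrightarrow\quad|A|\leq C/r\ \text{ in }C_{r/2}(X_0,t_0).
\end{equation}

We apply these results to the approximation of Evans and Spruck~\cite{ES1}. The solution $u$ is supported in some set $B_R\times[0,T-1]$.
Its $4R\mathbb{Z}^n$-periodic extension, which we still call $u$, is the unique periodic solution with the extended datum $g$; see~\cite{G}.
Let $N_t^\eps=\{x_{n+1}=u^\eps(x,t)/\eps\}$ be the mean curvature flow starting from the graph of $g/\eps$. It is smooth and periodic for all times,
the functions $u^\eps$ are uniformly Lipschitz, and $u^\eps\to u$ locally uniformly. If $\nu$ is the upward normal, then
$$
\phi:=\frac{\nu_{n+1}}{\eps}=\frac1{\sqrt{\eps^2+|\nabla u^\eps|^2}}\geq c>0\qquad\text{satisfies}\qquad\Box\phi=|A|^2\phi .
$$
This is the Jacobi field of the foliation by the vertical translates of $N^\eps_t$.

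\begin{lemma}\label{lem:classical}
Let $M:=\|D^2g\|_{L^\infty}$, $0<\eps<1$, and $0<\delta<1$. We then have:

{\rm (a)} $2\,|(Y-X)\cdot\nu(X)|\leq M\phi(X)\,|Y-X|^2$ for all $X,Y\in N^\eps_t$ and $t\geq0$.

{\rm (b)} Let $q:=\phi^{-\delta}\big(|A|^2+|\nabla\log\phi|^2\big)$, and let $\widehat N_t^\eps$ be one period of $N^\eps_t$. Then
$$
\eps\int_0^T\int_{\widehat N_t^\eps}(q+\phi)\,d\mu\,dt\leq C,\qquad\text{with $C$ independent of $\eps$.}
$$
\end{lemma}

\begin{proof}
(a) At $t=0$, if $X$ and $Y$ lie above $x$ and $y$, then
$$
(Y-X)\cdot\nu(X)=\phi(X)\big(g(y)-g(x)-\nabla g(x)\cdot(y-x)\big),
$$
and the inequality is Taylor's theorem. By \cite{A} and \cite[Theorem~2]{ALM}, the function
$k(X):=\sup_{Y\neq X}2|(Y-X)\cdot\nu(X)|/|Y-X|^2$ satisfies $\Box k\leq|A|^2k$ in the viscosity sense on any closed embedded flow, with no assumption on the sign of the
mean curvature. The proof is a computation at the points where the supremum is attained, or at $X$ alone if the supremum is approached as $Y\to X$.
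It therefore applies to periodic graphs wherever $k>0$, since the quotient tends to zero as $|Y|\to\infty$. Both $k$ and $\phi$ are periodic,
and hence $k\leq M\phi$ by the maximum principle.

(b) We have
\begin{equation}\label{log}
\Box\log\phi=|A|^2+|\nabla\log\phi|^2,
\end{equation}
and thus $\Box\phi^{-\delta}\leq-\delta q$. Since the area element decreases along the flow, the integral of $\delta q$ is at most
$\int_{\widehat N_0^\eps}\phi^{-\delta}d\mu$. To conclude, note that $\eps\phi\,d\mu=dx$ and that $\phi\geq c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Fix $\beta\in(0,1)$ and let $\delta:=\beta/(2n+6)$. It is enough to prove that
\begin{equation}\label{goal}
\Hc_2^{n-1+\beta}(\Sing\Gamma^\lambda)=0\qquad\text{for almost every }\lambda .
\end{equation}
Indeed, we may then let $\beta\downarrow0$ along a sequence, and the bound on time slices follows by counting cylinders as in Theorem~\ref{thm:main}~(b).

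Since $\int_\R e^{-|x_{n+1}-\lambda/\eps|}\,d\lambda=2\eps$, Lemma~\ref{lem:classical}~(b) and Fatou's lemma give the following for almost every $\lambda$.
Along a sequence $\eps\downarrow0$, the translated flows $N_t^\eps-(\lambda/\eps)e_{n+1}$, which from now on we call $N_t^\eps$, satisfy
\begin{equation}\label{budget}
\int_0^T\int_{\widehat N_t^\eps}(q+\phi)\,e^{-|x_{n+1}|}\,d\mu\,dt\leq C .
\end{equation}
We also discard the countably many values that $u$ takes at its local maxima and minima. Each point of $\Gamma^\lambda$ is then a limit
both of points where $u>\lambda$ and of points where $u<\lambda$. Since $N_t^\eps=\{u^\eps-\lambda=\eps x_{n+1}\}$, it follows that
\begin{equation}\label{hausdorff}
\text{the tracks of $N_t^\eps$ converge to $\Gamma^\lambda\times\R$, locally in the Hausdorff sense.}
\end{equation}

By \eqref{budget}, a subsequence of the measures $\omega^\eps:=q\,d\mu\,dt$ converges to a Radon measure $\omega$ in $\R^{n+1}\times(0,T)$.
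By Vitali's covering lemma,
\begin{equation}\label{morrey}
\sup_{0<\ell<1}\ell^{-n-\beta}\,\omega(C_\ell(X_0,t_0))<\infty
\end{equation}
for $\Hc_2^{n+\beta}$-almost every $(X_0,t_0)$. We claim that, if $X_0=(x_0,z_0)$, $(x_0,t_0)\in\Gamma^\lambda$, and \eqref{morrey} holds,
then $(x_0,t_0)$ is regular. This gives $\Hc_2^{n+\beta}(\Sing\Gamma^\lambda\times\R)=0$, and \eqref{goal} follows by slicing in $x_{n+1}$.

To prove the claim we choose a small $r_0$, then $r\ll r_0$, and then $\eps$. The constants below may depend on $\lambda$ and on $(X_0,t_0)$,
but not on these three parameters. Let $\Phi:=r_0^{-n-3}$ and $G:=\Psi(\log(\phi/\Phi))$, where $\Psi$ is smooth and nondecreasing,
$\Psi=0$ in $(-\infty,0]$, and $\Psi=1$ in $[1,\infty)$. By \eqref{log},
\begin{equation}\label{G}
0\leq G\leq\phi/\Phi\qquad\text{and}\qquad\Box G\leq C\Phi^\delta q .
\end{equation}
Take any $(X',t')\in C_r(X_0,t_0)$ and write $\rho=\rho_{X',t'}$. We estimate separately the integrals of $G\rho$ and of $(1-G)\rho$ at time $t'-r^2$.

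If $\eps$ is small, \eqref{morrey} gives $\omega^\eps(C_\ell(X',t'))\leq C\ell^{n+\beta}$ for $r\leq\ell\leq1$. For $\ell\geq1$, \eqref{budget} bounds this measure by $Ce^{2\ell}$.
By the Gaussian decay of $\rho$, the integral of $\rho\,d\omega^\eps$ over the region $\{\ell^2\leq t'-t\leq4\ell^2\}$ is then at most $C\ell^\beta$,
for $r\leq\ell\leq 2r_0$. Summing over dyadic values of $\ell$,
$$
\int_{t'-2r_0^2}^{t'-r^2}\int_{N_t^\eps}q\rho\,d\mu\,dt\leq Cr_0^\beta .
$$
By \eqref{budget}, there is a time $t_1\in(t'-2r_0^2,t'-r_0^2)$ at which $\int_{N^\eps_{t_1}}\phi\rho\,d\mu\leq Cr_0^{-n-2}$.
We integrate \eqref{huisken} from $t_1$ to $t'-r^2$ and use \eqref{G}, to get
\begin{equation}\label{bad}
\int_{N^\eps_{t'-r^2}}G\rho\,d\mu\leq C\Phi^{-1}r_0^{-n-2}+C\Phi^\delta r_0^\beta=Cr_0+Cr_0^{\beta/2}\leq\frac{\eta_0}2 .
\end{equation}
The last inequality determines our choice of $r_0$.

The function $1-G$ is supported in $P:=N^\eps_{t'-r^2}\cap\{\phi\leq e\Phi\}$. By Lemma~\ref{lem:classical}~(a), each point of $P$ has a tangent ball
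of radius $a:=(eM\Phi)^{-1}$ below the graph and another one above it. For $X,Y\in P$, the lower ball at one point is disjoint from the upper ball at the other.
That is, $|X-Y\pm a(\nu(X)+\nu(Y))|\geq2a$. Adding the squares of these two inequalities gives $a|\nu(X)-\nu(Y)|\leq|X-Y|$.
Together with Lemma~\ref{lem:classical}~(a), this shows that for small $\kappa$ the intersection of $P$ with any ball of radius $\kappa a$ is contained in a single
Lipschitz graph of slope at most $C\kappa$.

Hence $P\cap B_{\kappa a}(X')$ contributes at most $1+C\kappa$ to $\int_P\rho\,d\mu$. Covering the rest of $P$ by balls of radius $\kappa a$, we see that its contribution
tends to zero with $r$, uniformly in $\eps$ and in $(X',t')$. Taking first $\kappa$ and then $r$ small, we obtain
$$
\int_{N^\eps_{t'-r^2}}(1-G)\rho\,d\mu\leq1+\frac{\eta_0}2 .
$$

This and \eqref{bad} give the hypothesis of \eqref{white} for all small $\eps$ in our sequence. Thus the flows $N_t^\eps$ have uniformly bounded curvature
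in $C_{r/2}(X_0,t_0)$. Since their Gaussian density ratios are at most $1+\eta_0<2$, in a smaller fixed cylinder they consist of a single graph,
and a subsequence converges smoothly there. By \eqref{hausdorff} the limit is $\Gamma^\lambda\times\R$. Therefore $(x_0,t_0)$ is regular, as claimed.
\end{proof}

\end{document}
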